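\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\exc}{ex}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\Xb}{\overline X}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Margulis asymptotics for generic Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Margulis' asymptotic formulas for closed geodesics, orbit points and volumes of balls for a $C^\infty$-generic metric in each conformal class on any closed manifold whose fundamental group is torsion-free, hyperbolic and not cyclic. There is no hypothesis on dimension, curvature or conjugate points. The count adapts the comparison between displacements and lengths used by Canary, Zhang, Zhu and Zimmer for relatively Anosov groups. The main new ingredient is a perturbation theorem which makes Busemann functions unique at almost every boundary point. In dimension at least three, genericity cannot be dropped.
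\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold with universal cover $(X,d)$, fundamental group $\Gamma$ and volume entropy $h$. The shortest loop in the free homotopy class of $\gamma\in\Gamma$ has length $L(\gamma):=\min_x d(x,\gamma x)$. When $g$ is negatively curved, Margulis \cite{margulis} proved that the number of classes with $L\le R$ is asymptotic to $e^{hR}/hR$, and that the volume of a ball of radius $R$ in $X$ is asymptotic to a multiple of $e^{hR}$.

These orders of magnitude only depend on the topology. If $\Gamma$ is torsion-free, word hyperbolic and not cyclic, then for every metric both formulas hold up to bounded multiplicative error, by Coornaert \cite{coornaert} and Coornaert--Knieper \cite{CK1,CK2}. The problem is whether the asymptotic formulas themselves survive when all geometric hypotheses on $g$ are removed. We show that generically they do.

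\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold whose fundamental group $\Gamma$ is torsion-free, hyperbolic and not cyclic. There is a $G_\delta$ set of smooth Riemannian metrics on $M$, which is $C^\infty$-dense in every conformal class, such that for each metric in this set, as $R\to\infty$,
\begin{enumerate}
\item $\#\{\text{conjugacy classes }[\gamma]: L(\gamma)\le R\}\sim \dfrac{e^{hR}}{hR}$,
\item $\#\{\gamma\in\Gamma: d(x,\gamma y)\le R\}\sim c(x)c(y)e^{hR}$ for all $x,y\in X$,
\item $\vol B(x,R)\sim c(x)\big(\int_M c\,d\!\vol\big)e^{hR}$ for all $x\in X$.
\end{enumerate}
Here $c$ is a positive continuous function on $M$ depending on the metric.
\end{theorem}

The theorem applies to every manifold which admits a negatively curved metric. It also applies to products of such manifolds with simply connected ones, and to their connected sums, which in general carry no metric without conjugate points.

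Two conditions on the metric enter the proof. Both concern the \emph{cross ratio}
\[
[x,x';y,y']:=d(x,y')+d(x',y)-d(x,y)-d(x',y').
\]
We call $g$ \emph{synchronizing} if for every compact $B\subset X$ and $\epsilon>0$ there are infinitely many $\gamma\in\Gamma$ with
\begin{equation}\label{eq:sync}
\abs{[x,x';y,y']}<\epsilon\quad\text{for all }x,x'\in B\text{ and }y,y'\in\gamma B.
\end{equation}
For such a metric, Busemann functions, Gromov products and cross ratios extend continuously to the Myrberg points of $\partial X$, a set of full measure for the Patterson--Sullivan measure $\mu$ (see Section \ref{sec:sync}). We then call $g$ \emph{non-arithmetic} if the cross ratios of quadruples of distinct Myrberg points generate a dense subgroup of $\Rb$. Fix $o\in X$, set $\abs\gamma:=d(o,\gamma o)$, and write $\mc D_z$ for the unit mass at $z$.

\begin{theorem}\label{thm:equi}
Let $M$ be as in Theorem \ref{thm:main}, and let $g$ be synchronizing and non-arithmetic. There is $\mathfrak m>0$ such that the measures
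\[
\nu_R:=e^{-hR}\sum_{\gamma\in\Gamma}\mc D_{\gamma^{-1}o}\otimes\mc D_{\gamma o}\otimes\mc D_{\abs\gamma-R}
\]
on $(X\cup\partial X)^2\times\Rb$ converge vaguely to $\mathfrak m^{-1}\mu\otimes\mu\otimes e^{ht}dt$. Moreover, $g$ satisfies (1), (2) and (3).
\end{theorem}

Theorem \ref{thm:main} is the combination of Theorem \ref{thm:equi} and the next result, which is the heart of the paper.

\begin{theorem}\label{thm:generic}
For $M$ as in Theorem \ref{thm:main}, the synchronizing non-arithmetic metrics form a $G_\delta$ set which is $C^\infty$-dense in every conformal class.
\end{theorem}

Some metrics have to be excluded. We do not know whether they form a nowhere dense set.

\begin{proposition}\label{prop:example}
If $M$ is as in Theorem \ref{thm:main} and $\dim M\ge3$, then $M$ has a smooth metric for which $e^{-hR}\#\{\gamma:\abs\gamma\le R\}$ does not converge.
\end{proposition}

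The strategy for Theorem \ref{thm:equi} comes from Canary--Zhang--Zhu--Zimmer \cite{CZZZ}, who follow Sambarino \cite{sambarino} and a suggestion of Roblin. They pass from periodic orbits to orbit points using two facts. First, off the diagonal, the displacement of an element exceeds its length by the Gromov product of its endpoints, up to a small error. Second, orbital measures are coarsely invariant under multiplication by $\Gamma$ on either side. No equidistribution of periodic orbits is available to us, so we go in the other direction. Recording $\abs\gamma-R$ turns the second fact into an exact invariance, which determines the limit of $\nu_R$. The first fact then counts closed geodesics.

For a general metric the Gromov product on $\partial X$ is only defined up to bounded error, and Theorem \ref{thm:generic} removes this obstacle. We cannot perturb along a closed geodesic with minimizing lifts, since we do not know that there is one. We use instead the Aubry set of a deck transformation and geodesics homoclinic to it.

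\medskip\noindent
{\bf Historical remarks:}
Roblin \cite{roblin} extended Margulis' results to CAT$(-1)$ spaces, and Link \cite{link} and Ricks \cite{ricks} treated rank one CAT$(0)$ spaces. Climenhaga--Knieper--War \cite{CKW} proved (1) for a class of manifolds without conjugate points. For that setting see also Wu \cite{wu1,wu2} and Pollicott--War \cite{PW}, who count volume and geodesic loops. When applied to Riemannian manifolds, all of these results exclude conjugate points. The counting theorems of Cantrell \cite{cantrell} for strongly hyperbolic metrics, and of Blayac--Canary--Zhu--Zimmer \cite{BCZZ}, assume a continuous Busemann cocycle on the boundary.

Schr\"oder \cite{schroeder} proved that on surfaces of higher genus Busemann functions are unique in almost every direction. He also observed that in any dimension it is enough to find one pair of boundary points joined by a unique minimizing geodesic. Lemma \ref{lem:uniform} is a variant of this observation. Aubry sets and static classes are due to Mather and Ma\~n\'e, see \cite{mather,CP}, and the use of concavity to get generic uniqueness goes back to Ma\~n\'e \cite{mane}. Synchronization is analogous to the memory loss property of max-plus matrices studied by Mairesse \cite{mairesse} and Merlet \cite{merlet}. The metric in Proposition \ref{prop:example} is in the spirit of Hedlund's example \cite{hedlund}.

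\section{Background}

Throughout, $M$ is as in Theorem \ref{thm:main} and $\pi\colon X\to M$ is the covering map. \emph{Segments}, \emph{rays} and \emph{lines} are unit speed, globally minimizing geodesics in $X$. The letter $C$ denotes constants which may change from line to line.

\subsection{Hyperbolic geometry}
The space $X$ is Gromov hyperbolic, and its compactification $\Xb=X\cup\partial X$ does not depend on the metric. For $x,y\in X$ put
\[
b_x:=d(x,\cdot)-d(x,o),\qquad G(x,y):=d(o,x)+d(o,y)-d(x,y).
\]
Thus $G$ is twice the Gromov product at $o$. For $\gamma\in\Gamma$ we have
\begin{equation}\label{eq:identities}
\begin{gathered}
b_y(x)=d(o,x)-G(x,y),\\
G(\gamma x,\gamma y)=G(x,y)+b_x(\gamma^{-1}o)+b_y(\gamma^{-1}o),\\
[x,x';y,y']=G(x,y)+G(x',y')-G(x,y')-G(x',y).
\end{gathered}
\end{equation}
We extend $G$ to $\Xb^2$ by lower limits. The \emph{stable length} of $\gamma$ is $\ell(\gamma):=\lim\abs{\gamma^n}/n\le L(\gamma)$. We use the following standard facts, see \cite{GH,BH}.

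\begin{enumerate}[label=(H\arabic*)]
\item Quasi-geodesics stay uniformly close to segments with the same endpoints. This applies to the segments of any metric which is $2$-biLipschitz to $g$. The distance from $o$ to a segment, ray or line joining $x$ to $y$ is $G(x,y)/2+O(1)$. The function $G$ is bounded on closed subsets of $\Xb^2$ which miss the diagonal of $\partial X$.
\item For every $r$ there are $r',r''$ with the following property. If consecutive points of a sequence $x_0,\dots,x_n$ are at distance at least $r'$, and the Gromov product of $x_{i-1}$ and $x_{i+1}$ at $x_i$ is always at most $r$, then every segment from $x_0$ to $x_n$ passes within $r''$ of the $x_i$, in order.
\item Every orbit in $\Xb$ accumulates on all of $\partial X$. If $\gamma_n^{-1}o\to\eta$ and $\gamma_no\to\xi$, with $\eta,\xi\in\partial X$, then $\gamma_n\to\xi$ uniformly on compact subsets of $\Xb\smallsetminus\{\eta\}$.
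\item Each $\gamma\ne1$ has exactly two fixed points $\gamma^\pm\in\partial X$. The stabilizer of either one, and of the pair, is the centralizer of $\gamma$, which is infinite cyclic. We have $\ell(\gamma)>0$ and $\abs{\gamma^n}=\abs n\ell(\gamma)+O_\gamma(1)$. Points on a line from $\gamma^-$ to $\gamma^+$ are moved by $\gamma$ a distance $\ell(\gamma)+O(1)$.
\item Say that $u\colon X\to\Rb$ is \emph{based at} $x\in\Xb$ if it is a locally uniform limit of functions $d(x_n,\cdot)-t_n$ with $x_n\to x$. Along any ray or line $c$ issuing from $x$, the oscillation of $u(c(t))-t$ is then uniformly bounded.
\end{enumerate}

\subsection{The Patterson--Sullivan measure and Myrberg points}
Let $\mu$ be a weak limit, as $s\searrow h$, of the probability measures $\mu_s$ proportional to $\sum_\gamma e^{-s\abs\gamma}\mc D_{\gamma o}$. Note that $\mu(\gamma E)\ge e^{-h\abs\gamma}\mu(E)$ for all Borel sets $E$. For $\xi\in\partial X$ let $D(\xi,T):=\{z\in\Xb:G(z,\xi)\ge2T\}$. Coornaert \cite{coornaert} proved that $\mu$ has support $\partial X$ and that, uniformly in $T\ge0$ and $\xi$,
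\begin{equation}\label{eq:coornaert}
\#\{\gamma:\abs\gamma\le T\}\asymp e^{hT},\qquad \mu(D(\xi,T))\asymp e^{-hT}.
\end{equation}
So $\mu$ has no atoms and is doubling for a visual metric. In particular, the Vitali covering lemma and the Lebesgue differentiation theorem are available.

A point $\xi\in\partial X$ is a \emph{Myrberg point} if for all distinct $\eta,\eta'\in\partial X$ there are $\gamma_n\in\Gamma$ with $\gamma_n^{-1}o\to\eta$ and $\gamma_n^{-1}\xi\to\eta'$. By (H3) this forces $\gamma_no\to\xi$. The set $\mc M$ of Myrberg points is $\Gamma$-invariant and does not depend on the metric. The next fact is classical.

\begin{lemma}\label{lem:myrberg}
$\mu(\mc M)=1$.
\end{lemma}

\begin{proof}
Let $O,O'\subset\Xb$ be open sets which meet $\partial X$ and have disjoint closures. Let $E$ be the set of $\xi\in\partial X$ for which no $\gamma$ satisfies $(\gamma^{-1}o,\gamma^{-1}\xi)\in O\times O'$. By second countability it suffices to show that $\mu(E)=0$. Finitely many translates of $O$ cover $\Xb$. So, given $\xi$ and $T$, there is $\gamma$ with $\gamma^{-1}o\in O$ such that $\gamma o$ is at bounded distance from the time $T$ point of a ray from $o$ to $\xi$. By (H1), $\gamma O'\subset D(\xi,T-C)$. This set misses $E$ and has measure at least $e^{-hT}/C$. Hence $E$ has no density points.
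\end{proof}

\begin{lemma}\label{lem:quadruple}
There are a closed ball $B\subset X$ and a constant $C$ such that for all but finitely many $\gamma\in\Gamma$ there are distinct $\xi,\xi',\eta,\eta'\in\mc M$ with the following property. If $x,x',y,y'\in X$ are close enough to $\xi,\xi',\eta,\eta'$ respectively, then for every metric $g'$ on $M$ which is $2$-biLipschitz to $g$,
\begin{enumerate}
\item every $g'$-segment from $y$ to $y'$ meets $B$ and afterwards $\gamma B$,
\item $\big|[x,x';y,y']_{g'}-2\abs\gamma_{g'}\big|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix three Myrberg points. By hyperbolicity, any point of $X$ has bounded Gromov product with two of them. Let $\xi,\eta$ be two such points for $\gamma o$, and let $\gamma^{-1}\xi',\gamma^{-1}\eta'$ be two such points for $\gamma^{-1}o$. If $\abs\gamma$ is large, then by (H1) and (H2) the $g'$-segments from $\{x,y\}$ to $\{x',y'\}$ pass at bounded distance from $o$ and then from $\gamma o$. Those from $x$ to $y$ pass near $o$, and those from $x'$ to $y'$ pass near $\gamma o$. All assertions follow.
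\end{proof}

\subsection{Synchronizing metrics}\label{sec:sync}
Let $\mc S$ be the set of synchronizing metrics. For fixed $B,\epsilon,\gamma$, condition \eqref{eq:sync} is $C^0$-open in the metric, so $\mc S$ is a $G_\delta$ set.

\begin{lemma}\label{lem:uniform}
Given $g\in\mc S$ and $\epsilon>0$, there is a $C^0$-open neighborhood $\mc U$ of $g$, consisting of metrics $2$-biLipschitz to $g$, with the following property. For every $\xi\in\mc M$ and compact $K\subset\Xb\smallsetminus\{\xi\}$ there is a neighborhood $O$ of $\xi$ such that
\[
\abs{[x,x';y,y']_{g'}}\le\epsilon\quad\text{for all } g'\in\mc U,\ x,x'\in K\cap X,\ y,y'\in O\cap X.
\]
\end{lemma}

\begin{proof}
Take $B$ from Lemma \ref{lem:quadruple}, and $\gamma$ satisfying both that lemma and \eqref{eq:sync}. Choose $\mc U$ so that \eqref{eq:sync} persists. Let $O_-,O_+$ be neighborhoods of the points $\eta,\eta'$ on which Lemma \ref{lem:quadruple}(1) holds. Since $\xi$ is a Myrberg point, (H3) provides $\beta\in\Gamma$ with $K\subset\beta O_-$ and $\xi\in O:=\beta O_+$. A segment from $x$ to $y$ passes through some $p\in\beta B$ and then some $q\in\beta\gamma B$. Choose $p',q'$ in the same way for $x',y'$. The triangle inequality gives $[x,x';y,y']\le[p,p';q,q']<\epsilon$. Exchanging $y$ and $y'$ gives the lower bound.
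\end{proof}

\begin{corollary}\label{cor:extension}
Let $g\in\mc S$.
\begin{enumerate}
\item The map $x\mapsto b_x$ extends continuously to $X\cup\mc M$, and $G$ is continuous on $(X\cup\mc M)^2$ off the diagonal of $\mc M$. The identities \eqref{eq:identities} extend by continuity.
\item $d\gamma_*\mu(\xi)=e^{-hb_\xi(\gamma o)}d\mu(\xi)$ for all $\gamma\in\Gamma$.
\item Let $\epsilon,\mc U$ be as in Lemma \ref{lem:uniform}. If $x,x',y,y'\in X$ are close enough to distinct points $\xi,\xi',\eta,\eta'\in\mc M$, then
\[
\abs{[\xi,\xi';\eta,\eta']_{g'}-[x,x';y,y']_{g'}}\le4\epsilon\quad\text{for all }g'\in\mc U\cap\mc S.
\]
In particular, $g'\mapsto[\xi,\xi';\eta,\eta']_{g'}$ is continuous on $\mc S$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Lemma \ref{lem:uniform}, because
\[
b_y(x)-b_{y'}(x)=G(x,y')-G(x,y)=[o,x;y,y'].
\]
For (2), pass to the limit in $d\gamma_*\mu_s(z)=e^{-sb_z(\gamma o)}d\mu_s(z)$, using (1) and Lemma \ref{lem:myrberg}. For (3), note that replacing $y$ by $y''$ changes $[x,x';y,y']$ by $[x,x';y'',y]$, and similarly for the other entries. Apply Lemma \ref{lem:uniform} at each of the four points, with $K$ a neighborhood of the other three.
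\end{proof}

\subsection{Min-plus matrices}
We multiply real $m\times m$ matrices by the rule $(AB)_{ik}=\min_j(A_{ij}+B_{jk})$. Adding a constant to a matrix means adding it to all entries. An \emph{edge} is a pair of indices $e=(i,j)$, and $A_e:=A_{ij}$.

Suppose that $QAQ=Q$. Then $Q_{ji}\le Q_{ji}+A_{ij}+Q_{ji}$, so $s(e):=A_{ij}+Q_{ji}\ge0$. We call $e$ \emph{critical} if $s(e)=0$. If an edge $e$ occurs $N\ge1$ times among $(i_1,j_1),\dots,(i_n,j_n)$, and $i_{n+1}$ is any index, then
\begin{equation}\label{eq:slack}
\sum_{t=1}^n\big(A_{i_tj_t}+Q_{j_ti_{t+1}}\big)\ge(N-1)s(e)-2\max_{k,l}\abs{(AQ)_{kl}}.
\end{equation}
Indeed, the terms from one occurrence up to the next add up to at least $s(e)$. The initial and final stretches are empty or bounded below by entries of powers of $AQ$, and these powers equal $AQ$. Since $(AQ)^n$ is bounded, \eqref{eq:slack} also shows that critical edges exist.

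\begin{lemma}\label{lem:matrix}
Let $\mc F$ be a non-empty family of $m\times m$ matrices such that $A_e-A_{e'}$ is bounded over all $A\in\mc F$ and all edges $e,e'$. Let $\mc T$ be the closure of the set of non-empty products of members of $\mc F$ plus constants. There is a finite set $\Sigma\subset\Rb$ such that for each $A\in\mc F$ there is $Q\in\mc T$ with $QAQ=Q$ and $A_e-A_{e'}\in\Sigma$ for all critical edges $e,e'$.
\end{lemma}

\begin{proof}
The oscillation of the entries of a product is at most that of its first factor plus that of its last. So $\mc T/\Rb$ is a compact topological semigroup. Any such semigroup $S$ has an idempotent $E$ for which $ESE$ is a group with identity $E$ \cite{numakura}. Adding a constant, we get $E\in\mc T$ with $EE=E$.

Given $A$, let $U:=EAE$. There is $Q\in E\mc TE$ with $UQ=E$ and $QU=E+\kappa$ for a constant $\kappa$. Computing $UQU$ shows that $\kappa=0$. Thus $QAQ=QUQ=Q$.

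Let $e=(i,j)$ be critical. Since $Q=EQE$, there are $k,l$ with
\[
-A_e=Q_{ji}=E_{jl}+Q_{lk}+E_{ki}.
\]
Then $U_{kl}\le E_{ki}+A_{ij}+E_{jl}=-Q_{lk}$. Choose $k',l'$ in the same way for a second critical edge $e'$. We get
\begin{align*}
E_{kk'}&\le U_{kl}+Q_{lk'}\le -Q_{lk}+E_{ll'}+Q_{l'k'},\\
E_{ll'}&\le Q_{lk'}+U_{k'l'}\le Q_{lk}+E_{kk'}-Q_{l'k'}.
\end{align*}
So $Q_{l'k'}-Q_{lk}=E_{kk'}-E_{ll'}$, and $A_e-A_{e'}$ is a signed sum of six entries of $E$. Let $\Sigma$ be the set of all such sums.
\end{proof}

\section{The proof of Theorem \ref{thm:equi}}

In this section $g$ is synchronizing and non-arithmetic. We first compare displacements with lengths. Next we show that every limit of $\nu_R$ is a multiple of $\mu\otimes\mu\otimes e^{ht}dt$, and then we identify the multiple. The three asymptotic formulas are deduced at the end.

\subsection{Displacements, lengths, and the Gromov product}
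The following is our version of \cite[Lem.\ 3.2]{CZZZ}.

\begin{lemma}\label{lem:length}
Suppose that $\gamma_n^{-1}o\to\eta$ and $\gamma_no\to\xi$, where $\eta,\xi\in\mc M$ are distinct. Then $\gamma_n^-\to\eta$, $\gamma_n^+\to\xi$, and
\begin{enumerate}
\item $d(x,\gamma_ny)-\abs{\gamma_n}\to b_\xi(x)+b_\eta(y)$ for all $x,y\in X$,
\item $\abs{\gamma_n}-\ell(\gamma_n)$ and $\abs{\gamma_n}-L(\gamma_n)$ both tend to $G(\eta,\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of (1) equals $b_{\gamma_ny}(x)+b_{\gamma_n^{-1}o}(y)$, which gives (1). By (H3), $\gamma_n$ maps any small neighborhood of $\xi$ into itself once $n$ is large. So $\gamma_n^ko\to\xi$ uniformly in $k\ge1$, and $\gamma_n^+\to\xi$. Likewise $\gamma_n^-\to\eta$. Averaging the identity
\[
|\gamma_n^{k+1}|-|\gamma_n^k|=\abs{\gamma_n}-G(\gamma_n^{-1}o,\gamma_n^ko)
\]
over $k$ proves the claim about $\ell$. If $z$ lies on a line from $\eta$ to $\xi$, then $b_\xi(z)+b_\eta(z)=-G(\eta,\xi)$. The claim about $L$ now follows from (1) and $\ell(\gamma_n)\le L(\gamma_n)\le d(z,\gamma_nz)$.
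\end{proof}

\subsection{The equidistribution step}
By \eqref{eq:coornaert}, $\nu_R\{t\le T\}\le Ce^{hT}$ for all $R$ and $T$, so the family $(\nu_R)$ is vaguely precompact. Let $\nu$ be a limit along a sequence $R_k\to\infty$. It is supported on $(\partial X)^2\times\Rb$.

We use the portmanteau theorem in the following form. Let $F\colon\Gamma\times\Rb\to\Rb$ be bounded and vanish for $t$ above some constant. Suppose that for $\nu$-almost every $(\eta,\xi,t)$ we have $F(\gamma_n,t_n)\to F_\infty(\eta,\xi,t)$ whenever $(\gamma_n^{-1}o,\gamma_no,t_n)\to(\eta,\xi,t)$. Then
\begin{equation}\label{eq:test}
e^{-hR_k}\sum_\gamma F(\gamma,\abs\gamma-R_k)\to\int F_\infty\,d\nu.
\end{equation}

Let $\Gamma$ act on $\mc M\times\Rb$ by $\beta(\xi,t):=(\beta\xi,t+b_\xi(\beta^{-1}o))$. By Corollary \ref{cor:extension}(2), this action preserves $\mu\otimes e^{ht}dt$. The next lemma is an essential value argument in the sense of Schmidt \cite{schmidt}.

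\begin{lemma}\label{lem:ergodic}
If $\varphi\colon\mc M\times\Rb\to\Rb$ is bounded, measurable, uniformly Lipschitz in $t$, and $\Gamma$-invariant almost everywhere, then it is constant almost everywhere.
\end{lemma}

\begin{proof}
Let $\xi_0\in\mc M$ be a Lebesgue point of $\varphi(\cdot,t)$ for all rational $t$, and put $\varphi_0:=\varphi(\xi_0,\cdot)$. Fix $\eta_0\in\mc M$ and choose $\gamma_n$ so that $x_n:=\gamma_n^{-1}o\to\eta_0$ and $\gamma_n^{-1}\xi_0$ tends to a different point. If $K\subset\partial X\smallsetminus\{\eta_0\}$ is compact, then $\gamma_nK\subset D_n:=D(\xi_0,\abs{\gamma_n}-C_K)$ by (H1). Hence, by \eqref{eq:coornaert},
\[
\int_K\abs{\varphi(\gamma_n\xi,t)-\varphi_0(t)}d\mu(\xi)\le e^{h\abs{\gamma_n}}\int_{D_n}\abs{\varphi(\xi,t)-\varphi_0(t)}d\mu(\xi)\to0
\]
for rational $t$. Along a subsequence, $\varphi(\gamma_n\xi,\cdot)\to\varphi_0$ locally uniformly for almost every $\xi$.

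For $\beta\in\Gamma$, invariance under $\gamma_n\beta\gamma_n^{-1}$ says that
\[
\varphi(\gamma_n\xi,t)=\varphi\big(\gamma_n\beta\xi,\ t-b_\xi(x_n)+b_\xi(\beta^{-1}o)+b_{\beta\xi}(x_n)\big).
\]
Let $n\to\infty$ and use \eqref{eq:identities}. We find that for almost every $\xi$ the number
\[
G(\xi,\eta_0)-G(\xi,\beta^{-1}\eta_0)-b_{\beta^{-1}\eta_0}(\beta^{-1}o)
\]
is a period of $\varphi_0$. Taking differences over two values of $\xi$ and two values of $\beta$, we see that $[\xi,\xi';\eta,\eta']$ is a period for almost all $\xi,\xi'$ and all $\eta,\eta'\in\Gamma\eta_0$. The periods form a closed group, so by continuity they include all cross ratios of distinct Myrberg points. Thus $\varphi_0$ is constant.

This holds for almost every $\xi_0$, so $\varphi$ does not depend on $t$. Then $\varphi(\xi)=\varphi(\gamma_n\xi)\to\varphi_0$ for almost every $\xi$.
\end{proof}

\begin{proposition}\label{prop:multiple}
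The measure $\nu$ is a multiple of $\mu\otimes\mu\otimes e^{ht}dt$.
\end{proposition}

\begin{proof}
Fix $\eta,\xi\in\partial X$ and $S,S'\ge0$. Let $\beta o$ and $\beta'o$ be orbit points nearest to the points at times $S$ and $S'$ on rays from $o$ to $\eta$ and $\xi$. If $\gamma^{-1}o\in D(\eta,S)$, $\gamma o\in D(\xi,S')$ and $\abs\gamma\ge S+S'$, then $|\beta'^{-1}\gamma\beta|\le\abs\gamma-S-S'+C$. The set $D(\xi,S-C)$ is a neighborhood of $D(\xi,S)\cap\partial X$ in $\Xb$, so \eqref{eq:coornaert} yields
\begin{equation}\label{eq:ac}
\nu\big(E\times E'\times(-\infty,T]\big)\le Ce^{hT}\mu(E)\mu(E')
\end{equation}
for visual balls $E,E'$. By the covering lemma this holds for all Borel sets. In particular, $\nu$ is concentrated on $\mc M^2\times\Rb$.

The bijection $\gamma\mapsto\beta\gamma$ replaces the atom $(\gamma^{-1}o,\gamma o,t)$ of $\nu_R$ by
\[
\big(\gamma^{-1}\beta^{-1}o,\ \beta\gamma o,\ t+b_{\gamma o}(\beta^{-1}o)\big).
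\]
The first coordinate moves a bounded distance. By \eqref{eq:test}, $\nu$ is therefore invariant under the action of $\Gamma$ on the last two coordinates. The bijection $\gamma\mapsto\gamma^{-1}$ shows that $\nu$ is symmetric in the first two.

Convolve $\nu$ in $t$ with a smooth compactly supported function. By \eqref{eq:ac}, the result has a density with respect to $\mu\otimes\mu\otimes e^{ht}dt$ which is bounded and uniformly Lipschitz in $t$. By Lemma \ref{lem:ergodic} this density depends only on the first coordinate, and by symmetry it is constant. Now use an approximate identity.
\end{proof}

\subsection{Identifying the constant}
Consider the space of triples $(x,u,\xi)$ with $x\in\Xb$, $u$ based at $x$, and $\xi\in\partial X$. The group acts on it by $\beta(x,u,\xi)=(\beta x,u\circ\beta^{-1},\beta\xi)$. We construct a partition of unity for this action.

Let $r:=\diam M$. Choose a continuous $\chi\colon\Xb\times\partial X\to[0,1]$ which vanishes near the diagonal of $\partial X$, and equals $1$ at $(x,\xi)$ whenever some ray or line from $x$ to $\xi$ comes within $r$ of $o$. Choose a compactly supported continuous $\psi\colon\Rb\to[0,1]$ equal to $1$ on $[-r,r]$. Set
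\[
w_0(x,u,\xi):=\chi(x,\xi)\psi(u(o)),\qquad w:=\frac{w_0}{\max\{1,\sum_{\beta\in\Gamma}w_0\circ\beta\}}.
\]
If $w_0$ and $w_0\circ\beta$ are both non-zero at some triple, then $\abs\beta$ is bounded, by (H1) and (H5). So $w$ is continuous. Every point of $X$ is within $r$ of $\Gamma o$, and hence
\begin{equation}\label{eq:partition}
\sum_{\beta\in\Gamma}w(\beta(x,u,\xi))=1
\end{equation}
whenever $u$ vanishes somewhere on a ray or line from $x$ to $\xi$. Define
\[
W(\eta,\xi):=\int_\Rb w(\eta,b_\eta+t,\xi)\,dt,\qquad \mathfrak m:=\iint W e^{hG}\,d\mu\,d\mu.
\]

Apply \eqref{eq:partition} to $(o,d(o,\cdot)-R,\xi)$ with $R\ge0$, integrate over $\xi$, and change variables by Corollary \ref{cor:extension}(2). This gives
\begin{align*}
1&=\sum_\gamma\int w\big(\gamma^{-1}o,\,b_{\gamma^{-1}o}+\abs\gamma-R,\,\zeta\big)e^{-hb_\zeta(\gamma^{-1}o)}d\mu(\zeta)\\
&=e^{-hR}\sum_\gamma\Psi(\gamma^{-1}o,\abs\gamma-R),
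\end{align*}
where
\[
\Psi(x,t):=e^{-ht}\int w(x,b_x+t,\zeta)e^{hG(x,\zeta)}d\mu(\zeta).
\]
The function $\Psi$ is bounded, compactly supported in $t$, and continuous on $(X\cup\mc M)\times\Rb$. If $\nu=\kappa\,\mu\otimes\mu\otimes e^{ht}dt$, then \eqref{eq:test} gives $1=\kappa\mathfrak m$. So all limits of $\nu_R$ agree, and the first assertion of Theorem \ref{thm:equi} is proved.

\subsection{Finishing the proof}
Apply \eqref{eq:test} to the indicator function of the condition $d(x,\gamma y)-\abs\gamma+t\le0$. By Lemma \ref{lem:length}(1), we obtain formula (2) with
\[
c(x):=(h\mathfrak m)^{-1/2}\int e^{-hb_\xi(x)}d\mu(\xi).
\]
This function is $\Gamma$-invariant because the count is. Integrating over $y$ in a bounded fundamental domain gives (3), by \eqref{eq:coornaert} and dominated convergence.

For (1) we distribute a weight over each non-trivial conjugacy class. Choose a representative $\gamma$, and let $\gamma_0$ be the generator of its centralizer with $\gamma_0^+=\gamma^+$. Modulo constants, the functions based at $\gamma^-$ form a compact space. Let $\rho$ be a $\gamma_0$-invariant probability measure on it, and define
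\[
\omega(\beta\gamma\beta^{-1}):=\iint w\big(\beta(\gamma^-,u+t,\gamma^+)\big)\,dt\,d\rho(u).
\]
This depends only on the coset $\beta\gen{\gamma_0}$, and only finitely many cosets have $\chi(\beta\gamma^-,\beta\gamma^+)\ne0$. We claim that
\begin{equation}\label{eq:weight}
\sum_{\gamma'\in[\gamma]}\omega(\gamma')=\ell(\gamma_0).
\end{equation}
To see this, normalize $u(o)=0$ and integrate \eqref{eq:partition} at $(\gamma^-,u-t,\gamma^+)$ over $u$ and over $t\in[0,T]$. For fixed $\beta$ we have $u(\gamma_0^n\beta^{-1}o)=n\ell(\gamma_0)+O(1)$. So the term indexed by $\beta\gamma_0^{-n}$ contributes exactly $\omega(\beta\gamma\beta^{-1})$ for $T/\ell(\gamma_0)+O(1)$ values of $n$, and the other values of $n$ contribute $O(1)$ in total. Dividing by $T$ and letting $T\to\infty$ proves \eqref{eq:weight}.

The function $\omega$ is bounded. If $\omega(\gamma)\ne0$, then $\abs\gamma\le\ell(\gamma)+C$ by (H1) and (H4). Together with \eqref{eq:weight}, this shows that $L=\ell+O(1)$ on $\Gamma$. In the situation of Lemma \ref{lem:length}, any normalized functions based at $\gamma_n^-$ converge to $b_\eta$, so $\omega(\gamma_n)\to W(\eta,\xi)$. We may thus apply \eqref{eq:test} to the product of $\omega(\gamma)$ with the indicator function of $t\le\abs\gamma-L(\gamma)$. By \eqref{eq:weight} and Lemma \ref{lem:length}(2),
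\[
e^{-hR}\sum_{[\gamma]:\,0<L(\gamma)\le R}\ell(\gamma_0)\ \longrightarrow\ \frac1{\mathfrak m}\iint W(\eta,\xi)\int_{-\infty}^{G(\eta,\xi)}e^{ht}\,dt\,d\mu\,d\mu=\frac1h.
\]
By \eqref{eq:coornaert}, there are $O(e^{h(1-\epsilon)R})$ classes with $L\le(1-\epsilon)R$, and $O(Re^{hR/2})$ classes of proper powers with $L\le R$. All other classes in the sum satisfy $(1-\epsilon)R-C\le\ell(\gamma_0)\le R$. Formula (1) follows. \qed

\section{The proof of Theorem \ref{thm:generic}}

Fix any smooth metric $g_0$, and an element $\alpha\neq1$ which generates its own centralizer. The argument has four steps. We first raise the metric so that the Aubry set of $\alpha$ has finitely many static classes. The cost of passing from this set to one of its translates is then described by a finite matrix, and we show that generically each entry is realized by a unique line. Using Lemma \ref{lem:matrix}, we build elements of $\Gamma$ which force all segments to follow one of these lines many times. Finally we rule out arithmeticity.

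\subsection{The Aubry set}
An \emph{$\alpha$-line} is a line from $\alpha^-$ to $\alpha^+$. Say that a closed subset of $M$ \emph{carries} $\alpha$ if it contains the projection of an $\alpha$-line for $g_0$. All $\alpha$-lines meet a fixed ball, and limits of $\alpha$-lines are $\alpha$-lines. So Zorn's lemma gives a minimal closed set $Y_0$ carrying $\alpha$. Let $Y:=\pi^{-1}(Y_0)$, and choose a smooth function $V\colon M\to[0,1]$ with zero set $Y_0$. We consider the metrics
\[
g_f:=(1+fV)^2g_0,\qquad f\in\mc P:=\{f\in C^\infty(M):0<f<1\}.
\]
A subscript $f$ or $0$ refers to $g_f$ or $g_0$. In the absence of a subscript we use $g_f$. Thus
\[
\len_f(\sigma)=\len_0(\sigma)+\int_\sigma fV\,ds_0.
\]
Since $d_f\ge d_0$, with equality along an $\alpha$-line in $Y$, the stable length $\ell:=\ell(\alpha)$ is the same for $g_0$ and all $g_f$.

Define
\[
\Phi(x,y):=\inf_{n\in\Zb}\big(d(x,\alpha^ny)-n\ell\big).
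\]
This function is finite, vanishes on the diagonal and satisfies the triangle inequality. A \emph{subsolution} is a $1$-Lipschitz function $u$ with $u\circ\alpha=u+\ell$. Both $\Phi(p,\cdot)$ and $-\Phi(\cdot,p)$ are subsolutions. A $1$-Lipschitz curve $c$ is \emph{calibrated} by $u$ if $u(c(t))-t$ is constant. Calibrated curves are minimizing, and so are concatenations of curves calibrated by the same $u$. Since minimizing curves have no corners, we get:
\begin{equation}\label{eq:graph}
\text{a $u$-calibrated curve which meets a $u$-calibrated line is contained in it.}
\end{equation}

The \emph{cost} of a path $\sigma$ from $x$ to $\alpha^nx$ is
\[
\len_f(\sigma)-n\ell=\big(\len_0(\sigma)-n\ell\big)+\int_\sigma fV\,ds_0.
\]
Both summands are non-negative, so the costs for any two members of $\mc P$ agree up to a bounded factor. The \emph{Aubry set} $\mc A$ consists of the points $x$ which admit such paths with $n\ge1$ and arbitrarily small cost. Concatenating translates, we may take $n$ arbitrarily large. Two points of $\mc A$ belong to the same \emph{class} if $\Phi(x,y)+\Phi(y,x)=0$. This sum is the infimum of the costs of paths from $x$ to $\gen\alpha x$ which visit $\gen\alpha y$.

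It follows that $\mc A$ and its classes do not depend on $f\in\mc P$. They are closed and $\alpha$-invariant, and $\mc A\subset Y$. Hyperbolicity gives $d(x,\alpha^nx)\ge n\ell+2d(x,\gen\alpha o)-C$ for large $n$, so $\mc A/\gen\alpha$ is compact.

\begin{lemma}\label{lem:aubry}
Let $f\in\mc P$.
\begin{enumerate}
\item Each $x\in\mc A$ lies on a curve $c_x$ which is contained in the class of $x$, is calibrated by every subsolution, and is an $\alpha$-line for both $g_0$ and $g_f$.
\item If a ray converges to $\alpha^+$ or $\alpha^-$, then its accumulation points in $X/\gen\alpha$ lie in $\mc A/\gen\alpha$.
\item Given $r,\epsilon>0$, every sufficiently long segment in the $r$-neighborhood of $\gen\alpha o$ comes within $\epsilon$ of $\mc A$.
\item The number of classes is finite and positive.
\item A line from $\alpha^-$ to a point other than $\alpha^+$ which is calibrated by a subsolution is not contained in $Y$.
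\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take unit speed paths from $x$ to $\alpha^{n_k}x$ with cost tending to $0$ and $n_k\to\infty$. Extend them equivariantly to curves $\sigma_k\colon\Rb\to X$ with $\sigma_k(0)=x$, and let $c_x$ be a subsequential limit. Every period of $\sigma_k$ has the same cost and visits $\gen\alpha x$, so $c_x$ lies in $\mc A$ and in the class of $x$. For a subsolution $u$, the function $t-u(\sigma_k(t))$ is non-decreasing, and over one period it grows by the cost. So $u$ calibrates $c_x$. Taking $u=\Phi_0(o,\cdot)$, which is $1$-Lipschitz for both metrics, shows that $c_x$ is a line for both. It stays near $\gen\alpha o$ and $u$ increases along it, so it is an $\alpha$-line.

(2) Let $c$ converge to $\alpha^+$ and let $u$ be a subsolution. The function $t-u(c(t))$ is monotone, and it is bounded by (H4), so it converges. Suppose that $\alpha^{-n_k}c(t_k)\to x$, where we may assume that $t_{k+1}-t_k\to\infty$. Then $u(c(t_k))=u(x)+n_k\ell+o(1)$, and so
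\[
d(x,\alpha^{n_{k+1}-n_k}x)=t_{k+1}-t_k+o(1)=(n_{k+1}-n_k)\ell+o(1).
\]
Hence $x\in\mc A$. The case of $\alpha^-$ is symmetric.

(3) Otherwise, translating by powers of $\alpha$ and passing to a limit produces an $\alpha$-line at distance at least $\epsilon$ from $\mc A$. This contradicts (2).

(4) By (2), $\mc A$ is not empty. By (1), the projection of any class is a closed subset of $Y_0$ carrying $\alpha$, so it is all of $Y_0$. But a fiber of $\pi$ meets $\mc A$ in finitely many $\gen\alpha$-orbits.

(5) Let $c$ be such a line, calibrated by $u$. Let $Z$ be the set of limits of sequences $\alpha^{n_k}c(t_k)$ with $t_k\to-\infty$. By (2), it is a non-empty closed $\alpha$-invariant subset of $\mc A$. Through each $x\in Z$ passes a $u$-calibrated line contained in $Z$, namely a limit of translates of $c$. By \eqref{eq:graph} this line is $c_x$. So $\pi(Z)$ carries $\alpha$, and therefore $Y=\bigcup_{\gamma\in\Gamma}\gamma Z$. By Baire's theorem, $Z$ has non-empty interior in $Y$. If $c$ were contained in $Y$, then some $\alpha^nc(t)$ would lie in this interior. So $c$ would meet $Z$, and would be an $\alpha$-line by \eqref{eq:graph}.
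\end{proof}

We fix representatives $p_1,\dots,p_m$ of the classes.

\subsection{Connecting lines}
Choose $\beta_0\in\Gamma\smallsetminus\gen\alpha$ and let $\mc B:=\{\beta_0^k:k\ge k_0\}$. For $k_0$ large, this infinite set has two properties.

\begin{enumerate}[label=(B\arabic*)]
\item The broken geodesics which spell words alternating between elements of $\mc B$ and large positive powers of $\alpha$ satisfy (H2) for $g_0$, with uniform constants. By (H1), the $g_f$-segments with the same endpoints follow them as well.
\item The unordered pairs $\{\alpha^-,\beta\alpha^+\}$, for $\beta\in\mc B$, have trivial stabilizers and lie in distinct $\Gamma$-orbits. None is in the orbit of $\{\alpha^-,\alpha^+\}$.
\end{enumerate}

Property (B1) holds because $\alpha$ and $\beta_0$ have no common fixed point. For (B2), note that by (H4) the points $\alpha^\pm$ lie in different orbits and have stabilizer $\gen\alpha$. So any element taking one of the pairs in (B2) to another lies in $\gen\alpha$. This group acts freely and properly on $\partial X\smallsetminus\{\alpha^\pm\}$, and the points $\beta_0^k\alpha^+$ are distinct and converge in that set.

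For $\beta\in\mc B$ define a matrix $A^\beta=A^\beta(f)$ by
\[
A^\beta_{ij}:=\inf_{n,n'\in\Zb}\Big(d_f(\alpha^{-n}p_i,\beta\alpha^{n'}p_j)-(n+n')\ell\Big).
\]
Since $p_i,p_j\in\mc A$, the infimum can be approached with $n,n'\to+\infty$. So (B1) gives
\begin{equation}\label{eq:oscillation}
A^\beta_{ij}=\abs\beta+O(1),\quad\text{uniformly in }\beta\in\mc B.
\end{equation}
As an infimum of increasing affine functions, each entry is concave and non-decreasing in $f$. Comparing with $(1\pm\epsilon)f$ shows that it is continuous in $f$.

Fix a countable dense subset $\mc V\subset C^\infty(M)$ containing the constant $1$. We call $f\in\mc P$ \emph{typical} if, for all $\beta,\beta'\in\mc B$ and all edges $e,e'$,
\begin{enumerate}[label=(T\arabic*)]
\item $s\mapsto A_e^\beta(f+sv)$ is differentiable at $0$ for every $v\in\mc V$,
\item $A^\beta_e-A^\beta_{e'}-A^{\beta'}_e+A^{\beta'}_{e'}$ is either non-zero at $f$ or identically zero near $f$.
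\end{enumerate}
Typical functions are residual in $\mc P$. Indeed, for a concave function $A$, each condition in (T1) says that
\[
\inf_{s>0}\frac{2A(f)-A(f+sv)-A(f-sv)}s=0.
\]
This defines a $G_\delta$ set, which omits only countably many points on each line in direction $v$. Each condition in (T2) excludes only the boundary of a closed set.

A \emph{minimizing sequence} for $\beta$ and $e=(i,j)$ is a sequence of unit speed paths $\sigma_k$ from $\alpha^{-n_k}p_i$ to $\beta\alpha^{n_k'}p_j$ with $n_k,n_k'\to\infty$ and $\len(\sigma_k)-(n_k+n_k')\ell\to A^\beta_e$. These paths minimize length up to $o(1)$. By (H1) they meet a fixed ball, and they subconverge to a line from $\alpha^-$ to $\beta\alpha^+$. We call any such limit a \emph{connecting line}.

\begin{proposition}\label{prop:lines}
Let $f$ be typical.
\begin{enumerate}
\item For each $\beta$ and $e$ there is exactly one connecting line $c^\beta_e$, up to parametrization. It is not contained in $Y$.
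\item If $c^\beta_e\ne c^\beta_{e'}$ and $\beta'\ne\beta$, then $A^\beta_e-A^\beta_{e'}\ne A^{\beta'}_e-A^{\beta'}_{e'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(\sigma_k)$ be a minimizing sequence. For $v\in\mc V$ and small $s$ of either sign,
\[
A^\beta_e(f+sv)\le A^\beta_e(f)+s\int_{\sigma_k}vV\,ds_0+o(1)\quad\text{as }k\to\infty.
\]
By (T1), the integral converges to the derivative of $A^\beta_e$ in the direction $v$. Hence the measures $\pi_*(V\,ds_0|_{\sigma_k})$ have bounded mass and converge weakly to a measure $\vartheta^\beta_e$ on $M$ which \emph{does not depend on the minimizing sequence}. Say that this measure \emph{charges} a line $c$ if $\vartheta^\beta_e(\pi(c)\smallsetminus Y_0)>0$. We determine which lines it charges.

If $z=\sigma_k(t)$, with $t$ measured from the initial point, then
\[
t-n_k\ell\ge\Phi(p_i,z),\qquad \len(\sigma_k)-t-n_k'\ell\ge\Phi(\beta^{-1}z,p_j).
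\]
The right sides add up to at least $A^\beta_e$, so both inequalities are equalities up to $o(1)$, uniformly in $t$. This has two consequences. First, every connecting line $c$ is calibrated by $\Phi(p_i,\cdot)$, so it leaves $Y$ by Lemma \ref{lem:aubry}(5). Lower semicontinuity of length gives $\vartheta^\beta_e\ge\pi_*(V\,ds_0|_c)$, so $c$ is charged. Second, by \eqref{eq:graph}, initial arcs of $\alpha^{n_k}\sigma_k$ of any fixed length converge to arcs of $c_{p_i}\subset Y$. Likewise, terminal arcs of $\alpha^{-n_k'}\beta^{-1}\sigma_k$ converge to arcs of $c_{p_j}\subset Y$.

Now take a minimizing sequence consisting of segments and converging to a connecting line $c$. Let $K\subset X\smallsetminus Y$ be a small closed ball. Each translate of $K$ met by $\sigma_k$ contributes a definite amount to $\int_{\sigma_k}V\,ds_0$. So boundedly many translates of $\sigma_k$ meet $K$. Their endpoints go to infinity by the previous paragraph, so along a subsequence they converge to finitely many lines. By (B1), a point of $\sigma_k$ which is far from $o$ is near $\gen\alpha o$ or $\beta\gen\alpha o$. Therefore each limit line is a translate of $c$ or of an $\alpha$-line. Over the interior of $K$, the measure $\vartheta^\beta_e$ is the sum of the measures $V\,ds_0$ on these lines. Since distinct lines meet in a countable set, we conclude:
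\begin{equation}\label{eq:charge}
\text{every line charged by $\vartheta^\beta_e$ is a $\Gamma$-translate of $c$ or of an $\alpha$-line.}
\end{equation}
Every connecting line is charged and has endpoints $\alpha^-$ and $\beta\alpha^+$. By \eqref{eq:charge} and (B2) it equals $c$. This proves (1).

If equality held in (2), then (T2) would give $\vartheta^\beta_e+\vartheta^{\beta'}_{e'}=\vartheta^\beta_{e'}+\vartheta^{\beta'}_e$. The left side charges $c^\beta_e$. By \eqref{eq:charge} and (B2), the right side does not.
\end{proof}

For $a\in\mc A$ in the class of $p_i$, put $\tau(a):=\Phi(p_i,a)=-\Phi(a,p_i)$. Then $\tau(\alpha a)=\tau(a)+\ell$. If $a'$ is in the class of $p_j$ and $\sigma$ is a path from $a$ to $\beta a'$, we say that $\sigma$ has \emph{type} $e=(i,j)$ and \emph{excess}
\[
\exc(\sigma):=\len(\sigma)+\tau(a)-\tau(a')-A^\beta_e.
\]

\begin{lemma}\label{lem:excess}
Let $f$ be typical. The excess is non-negative. Given $\beta$, $e$, a point $z\in c^\beta_e$ and $\epsilon>0$, there is $\rho>0$ such that every path $\sigma$ as above of type $e$ with $\exc(\sigma)\le\rho$, $\tau(a)\le-1/\rho$ and $\tau(a')\ge1/\rho$ meets $B(z,\epsilon)$.
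\end{lemma}

\begin{proof}
There are arbitrarily large $n,n'$ and paths from $\alpha^{-n}p_i$ to $a$ and from $\beta a'$ to $\beta\alpha^{n'}p_j$ whose lengths are arbitrarily close to $n\ell+\tau(a)$ and $n'\ell-\tau(a')$. Attaching them to $\sigma$ shows that $\exc(\sigma)\ge0$. In the same way, a sequence of paths satisfying the hypotheses with $\rho\to0$ extends to a minimizing sequence. The endpoints of the original paths tend to $\alpha^-$ and $\beta\alpha^+$, so these paths have the same limit $c^\beta_e$ as their extensions.
\end{proof}

\subsection{The synchronization step}

\begin{proposition}\label{prop:sync}
If $f$ is typical, then $g_f$ is synchronizing. Moreover, for every $s\in(0,1)$ the function $\abs\gamma_f-\abs\gamma_{sf}$ is unbounded on $\Gamma$.
\end{proposition}

\begin{proof}
By \eqref{eq:oscillation}, Lemma \ref{lem:matrix} applies to the family $\{A^\beta\}$. It assigns a matrix $Q$ and a set of critical edges to each $\beta$. Suppose that every $\beta\in\mc B$ had two critical edges $e,e'$ with $c^\beta_e\ne c^\beta_{e'}$. The triple $(e,e',A^\beta_e-A^\beta_{e'})$ takes finitely many values, so it would be the same for two different $\beta$. This contradicts Proposition \ref{prop:lines}(2). We may therefore fix $\beta$, $A=A^\beta$ and $Q$ such that \emph{all critical edges have the same connecting line} $c$.

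Fix $z\in c\smallsetminus Y$, a compact set $B\subset X$, and $\epsilon>0$ so small that the closed ball of radius $3\epsilon$ about $z$ misses $Y$ and embeds in $M$. Let $\rho$ satisfy Lemma \ref{lem:excess} for all critical edges. Let $n>1/\epsilon$ be a large integer. The constants $C$ below may depend on all previous choices, but not on $n$.

We first construct $\gamma$. Choose $\beta_1',\dots,\beta_k'\in\mc B$ and $\kappa\in\Rb$ such that the entries of $A^{\beta_1'}\cdots A^{\beta_k'}$ are within $1/n$ of those of $Q+\kappa$. Let $(\beta_1,\dots,\beta_J)$ be the sequence $(\beta,\beta_1',\dots,\beta_k')$ repeated $n$ times. Call the first position of each repetition \emph{marked}. Since $(AQ)^n=AQ$, there are indices $i_0,\dots,i_J$ with
\[
\sum_{j=1}^JA^{\beta_j}_{i_{j-1}i_j}\le n\kappa+C.
\]
Choose exponents $n_j,n_j'$, all very large in terms of $J$, $B$ and $\rho$, such that
\[
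d\big(\alpha^{-n_j}p_{i_{j-1}},\beta_j\alpha^{n_j'}p_{i_j}\big)\le(n_j+n_j')\ell+A^{\beta_j}_{i_{j-1}i_j}+1/J.
\]
Set $\gamma_0:=1$, $\gamma_j:=\gamma_{j-1}\alpha^{n_j}\beta_j\alpha^{n_j'}$ and $\gamma:=\gamma_J$. The triangle inequality gives
\begin{equation}\label{eq:upper}
\abs\gamma\le\ell\sum_j(n_j+n_j')+n\kappa+C.
\end{equation}

Now let $\sigma$ be any segment from $B$ to $\gamma B$. By (B1) and (H1), it follows the sets $\{\gamma_j\alpha^to:-n_j'\le t\le n_{j+1}\}$, for $0<j<J$, in order and within distance $C$. By Lemma \ref{lem:aubry}(3) it passes, in order, within $1/J$ of points $\gamma_ja_j$, where $a_j\in\mc A$ and $d(o,a_j)$ is bounded in terms of $J$ and $B$. Put $a_0=a_J=p_1$.

Cutting $\sigma$ at these places and attaching segments, we obtain paths $\sigma_j$ from $\gamma_{j-1}a_{j-1}$ to $\gamma_ja_j$ with $\sum_j\len(\sigma_j)\le\abs\gamma+C$. The translate
\[
\hat\sigma_j:=(\gamma_{j-1}\alpha^{n_j})^{-1}\sigma_j
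\]
joins $\alpha^{-n_j}a_{j-1}$ to $\beta_j\alpha^{n_j'}a_j$. Let $e_j$ be its type. When we add the excesses the terms $\tau(a_j)$ cancel, and \eqref{eq:upper} yields
\[
\sum_j\exc(\hat\sigma_j)+\sum_jA^{\beta_j}_{e_j}\le n\kappa+C.
\]
The second index of $e_j$ is the first index of $e_{j+1}$. So if an edge $e$ occurs at $N\ge1$ marked positions, then \eqref{eq:slack} gives
\[
\sum_jA^{\beta_j}_{e_j}\ge n\kappa+(N-1)s(e)-C.
\]
Hence the total excess is at most $C$, and at most $C$ marked positions have non-critical type. As the exponents are large, Lemma \ref{lem:excess} applies to $\hat\sigma_j$ at all but $C$ marked positions. We have shown that
\begin{equation}\label{eq:balls}
\sigma\text{ meets all but $C$ of the $n$ balls }B(\gamma_{j-1}\alpha^{n_j}z,2\epsilon),\ j\text{ marked}.
\end{equation}

If $n>2C$, then any two segments from $B$ to $\gamma B$ meet a common ball in \eqref{eq:balls}. Exchanging their tails there shows that $\abs{[x,x';y,y']}\le8\epsilon$ for all $x,x'\in B$ and $y,y'\in\gamma B$. Since $\abs\gamma\to\infty$ with $n$, the metric $g_f$ is synchronizing.

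Finally, let $\sigma$ be a segment from $o$ to $\gamma o$, taking $o\in B$. By \eqref{eq:balls} and the choice of $\epsilon$,
\[
\abs\gamma_f-\abs\gamma_{sf}\ge(1-s)\int_\sigma fV\,ds_0\to\infty\quad\text{as }n\to\infty.\qedhere
\]
\end{proof}

\subsection{Finishing the proof}
There are typical functions arbitrarily $C^\infty$-close to $0$, and $g_0$ was arbitrary. So by Proposition \ref{prop:sync}, the $G_\delta$ set $\mc S$ is dense in every conformal class.

For $q\ge1$ let $\mc N_q$ be the set of metrics in $\mc S$ for which some integer combination of cross ratios of Myrberg points lies in $(0,1/q)$. The set in Theorem \ref{thm:generic} is $\bigcap_q\mc N_q$. Each $\mc N_q$ is open in $\mc S$ by Corollary \ref{cor:extension}(3). By Baire's theorem, it remains to approximate $g_f$, for typical $f$, by conformal metrics in $\mc N_q$.

Let $\mc U$ be given by Lemma \ref{lem:uniform} for $g_f$ and $\epsilon=1/(40q)$. Take $s<1$ so close to $1$ that $g_{tf}\in\mc U$ for all $t\in[s,1]$. By Proposition \ref{prop:sync}, we can choose $\gamma$ with $\abs\gamma_f-\abs\gamma_{sf}$ as large as we like. Choose $N$ so that $N\ell$ is within $\ell$ of the mean of $\abs\gamma_f$ and $\abs\gamma_{sf}$. Recall that $|\alpha^N|=N\ell+O(1)$ for both metrics.

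Apply Lemma \ref{lem:quadruple} to $\gamma$ and to $\alpha^N$. We obtain two quadruples in $X$, which we take close enough to the boundary for Corollary \ref{cor:extension}(3) to hold. Let $H(g')$ be the difference of their $g'$-cross ratios. Then $H$ is continuous on $\mc U$ and
\[
H(g')=2\abs\gamma_{g'}-2|\alpha^N|_{g'}+O(1),
\]
with error independent of $\gamma$ and $N$. So we may assume that $H(g_{sf})<0$ and $H(g_f)>1$. Hence $H(g_{tf})=1/(2q)$ for some $t\in[s,1]$.

For $g'\in\mc U\cap\mc S$, the number $H(g')$ is within $8\epsilon=1/(5q)$ of a difference of two cross ratios of Myrberg points. Thus every metric in $\mc S$ close enough to $g_{tf}$ lies in $\mc N_q$. Such metrics accumulate at $g_{tf}$ within its conformal class. Letting $s\to1$ proves Theorem \ref{thm:generic}, and with it Theorem \ref{thm:main}. \qed

\section{The proof of Proposition \ref{prop:example}}

Let $S$ be a finite symmetric generating set of $\Gamma$, with word length $\|\cdot\|$. We find a constant $C$ and, for each $T\ge3$, a smooth metric with
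\begin{equation}\label{eq:word}
T\|\gamma\|\le\abs\gamma\le T\|\gamma\|+C\quad\text{for all }\gamma\in\Gamma.
\end{equation}
For $T>C+1$ the counting function is then constant on each interval $[kT+C,kT+C+1]$. In view of \eqref{eq:coornaert}, this proves the proposition.

Let $I$ be a closed cube of dimension $\dim M-1\ge2$. Embed the slab $I\times[-1,1]$ in $M$ with center $\pi(o)$. In $I$ take a linear horseshoe with one branch for each $s\in S$. It consists of pairwise disjoint boxes $H_s$ and pairwise disjoint boxes $H_s'$ in the interior of $I$, and affine bijections $a_s\colon H_s\to H_s'$ whose orientations we may prescribe. It has a compact invariant set $K_0$, interior to both $\bigcup H_s$ and $\bigcup H_s'$, in which every word in $S$ occurs as an itinerary.

Since $\dim M\ge3$, we can attach disjoint embedded $1$-handles to the slab, one representing each $s\in S$. With suitable orientations of the $a_s$, they give tubes $H_s\times[0,T]\to M$ which send $(p,t)$ to the point $(p,t)$ of the slab for $t\le1$, and to the point $(a_s(p),t-T)$ for $t\ge T-1$. The field $\partial_t$ and the form $dt$ are well defined on the union of the slab and the tubes. Let $K$ be the union of the orbits of $\partial_t$ through $K_0\times\{0\}$. It is compact.

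Choose smooth functions $\chi_s\colon I\to[0,1]$ with disjoint supports, equal to $1$ on $H_s$. Choose $\chi_s'$ in the same way for $H_s'$. On the lift of the slab centered at $\gamma o$, define
\[
F(p,t):=T\|\gamma\|+\begin{cases}t\sum_s\chi_s(p)\big(\|\gamma s\|-\|\gamma\|\big)&\text{if }t\ge0,\\[2pt] \abs t\sum_s\chi'_s(p)\big(\|\gamma s^{-1}\|-\|\gamma\|\big)&\text{if }t\le0.\end{cases}
\]
On the lifted tube from $\gamma$ to $\gamma s$, define $F(p,t):=T\|\gamma\|+t(\|\gamma s\|-\|\gamma\|)$. These formulas agree on overlaps and give a Lipschitz function, which we extend to a Lipschitz function on $X$.

Call a smooth metric on an open subset of $M$ \emph{admissible} if $\abs{\partial_t}=1$ along $K$ and its lift satisfies $dF(v)^2\le\abs v^2$ almost everywhere. Both conditions are preserved by partitions of unity. On $M\smallsetminus K$, a large multiple of any metric of $M$ is admissible. Near the lift of $K$, the function $F$ depends only on $t$ and has slope at most $1$ in absolute value. So near $K$, any metric making $\partial_t$ a unit normal to $\ker dt$ is admissible. Gluing gives an admissible metric on $M$.

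Over the slab, neither $K$ nor the finitely many forms $dF$ depend on $T$. We can thus use one admissible metric for all $T$ near a fixed closed cube in $\mathrm{int}(I)\times\{0\}$ which contains $\pi(o)$ and $K_0\times\{0\}$. Since $F$ is $1$-Lipschitz and $F(\gamma o)=T\|\gamma\|$, the lower bound in \eqref{eq:word} holds. For the upper bound, follow an orbit in $K$ whose itinerary is a shortest word for $\gamma$, and join its ends to $o$ and $\gamma o$ inside lifts of that cube. \qed

\end{document}
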